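\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Zp{\mathbb{Z}_+}
\def\g{\mathfrak{g}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\Hi{\mathcal{H}}
\def\I{\mathcal{I}}
\def\E{\mathbb{E}}
\def\vi{{\boldsymbol i}}
\def\vs{{\boldsymbol s}}
\def\ve{{\boldsymbol\epsilon}}
\def\vg{{\boldsymbol\gamma}}
\def\vd{{\boldsymbol\delta}}
\def\one{\mathbf{1}}
\def\la{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cro}{cr}

\begin{document}

\title[Rogers--Ramanujan identities for braids]
{Rogers--Ramanujan identities for positive braids and the
C\'ordova--Shao conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Bose--Fermi identity is proved for every simple Lie algebra and every
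positive word in its braid group. Powers of a Coxeter element give
sum-equals-product identities of Rogers--Ramanujan type for all root systems
and all moduli that exceed, and are prime to, the Coxeter number.
This proves the conjecture of C\'ordova and Shao that, for coprime $r+1$ and
$k$, the trace of the Kontsevich--Soibelman operator of the
$(\mathrm A_r,\mathrm A_{k-1})$ Argyres--Douglas theory is the vacuum
character of a $W$-algebra minimal model, together with its extension to
types D and E. Without coprimality we evaluate the trace with all its
flavour fugacities.
\end{abstract}

\maketitle

\section{Introduction}

The second Rogers--Ramanujan identity states that
\begin{equation}\label{RR}
\sum_{n=0}^{\infty}\frac{q^{n^2+n}}{(q)_n}=\frac{1}{(q^2,q^3;q^5)_{\infty}}.
\end{equation}
As usual $(a;q)_n=\prod_{j=0}^{n-1}(1-aq^j)$ and $(q)_n=(q;q)_n$, and several
arguments before the semicolon denote a product.
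Bailey's lemma~\cite{Bailey49} embeds \eqref{RR} in a chain of identities, and
the Burge transform~\cite{Burge93} embeds it in a tree. Each of these
identities equates a multiple sum (the fermionic side) with an alternating
sum (the bosonic side). Both methods rest on the $q$-Saalsch\"utz sum. By
generalizing that sum, Schilling and Warnaar~\cite{SW00} extended the tree to
arbitrary level. The underlying Lie algebra is A$_1$ throughout.

To pass to other Lie algebras we start from a less familiar form of
\eqref{RR}, whose summand is a square:
\begin{equation}\label{RR2}
(q)_{\infty}^2\sum_{m,n=0}^{\infty}\frac{q^{mn+m+n}}{(q)_m^2(q)_n^2}
=\frac{1}{(q^2,q^3;q^5)_{\infty}}.
\end{equation}
Of the $q$-Saalsch\"utz sum we only need the limiting case
\begin{equation}\label{qS}
\sum_{j=0}^{\min(m,n)}\frac{(-1)^jq^{j(j-1)/2}}{(q)_j(q)_{m-j}(q)_{n-j}}
=\frac{q^{mn}}{(q)_m(q)_n},
\end{equation}
which is the identity behind Bailey's lemma with $q$ replaced by $1/q$.

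Let $\g$ be any simple Lie algebra. We attach a transformation to each simple
root of $\g$. Composing these gives a tree of Bose--Fermi identities, one for
each word in the simple roots. The result is Theorem~\ref{main}, and its main
consequences are as follows.
\begin{enumerate}
\item
Let $\g$ be simply laced, with Coxeter number $h$ and exponents
$e_1,\dots,e_r$. For $k\geq 1$ prime to $h$ we show in Section~\ref{sec RR}
that
\begin{equation}\label{ADE}
(q)_{\infty}^{r(k-1)}\sum_{\vs}S_{\vs}^2
=\prod_{i=1}^r\prod_{j=1}^{k-1}\frac{1}{(q^{e_i+j};q^{h+k})_{\infty}},
\end{equation}
where $S_{\vs}$ is the explicit finite sum \eqref{S}. For $\g=\mathrm A_1$ and
$k=3$ this is \eqref{RR2}. There are companion identities for the types B, C,
F and G.

The product in \eqref{ADE} is the quotient of the principally specialized
characters of the $\hat\g$-modules $L(k\Lambda_0)$ and $L(\Lambda_0)$. It is
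also the normalized vacuum character of the minimal model $W_{\g}(h,h+k)$.
Sum sides for such products have been sought since the work of Lepowsky and
Wilson~\cite{LW84}. Infinite families were found for A$_1$ in
Ref.~\cite{Andrews74}, for A$_2$ in Refs.~\cite{ASW99,Warnaar23}, and recently
for A$_r$ in Ref.~\cite{HLO26}. Ref.~\cite{GOW16} treats other products
attached to classical root systems. The identities of Ref.~\cite{CF13} cover
all root systems, but evaluate branching functions, which in general are not
products. We know of no earlier family that covers the products \eqref{ADE}
for the exceptional algebras.

\item
Building on Ref.~\cite{CNV10}, C\'ordova and Shao~\cite{CS16} proposed that
the Schur index of a four-dimensional $\mathcal N=2$ theory is the trace of a
product of quantum dilogarithms. For the theories
$(\mathrm A_r,\mathrm A_{k-1})$ with $k$ prime to $r+1$ they conjectured that
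this trace is the product in \eqref{ADE}. The corresponding characters for
types D and E are given in Ref.~\cite{SXY17}. The identities for $r=1$ are
known, see Ref.~\cite{JM21}, but to our knowledge the general case has
remained open. We prove it in Section~\ref{sec CS}.

\item
When $k$ is not prime to $h$ the trace may depend on further variables, and
we compute it as well. If $h$ divides $k$, the result is the index predicted in
type A by Buican and Nishinaka~\cite{BN17}. It gives fermionic forms for false
theta functions of arbitrary rank (Section~\ref{sec special}).
\end{enumerate}

Two limitations should be noted. Like the identities of Ref.~\cite{ASW99}, and
unlike those of Refs.~\cite{Warnaar23,HLO26}, equation \eqref{ADE} contains a
power of $(q)_\infty$, so it is not a subtraction-free formula for the
character. Also, we only treat the vacuum module.

\section{A Bose--Fermi identity for positive braids}

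Let $\g$ have simple roots $\alpha_1,\dots,\alpha_r$, simple reflections
$\sigma_1,\dots,\sigma_r$, Weyl group $W$ and Weyl vector $\rho$. The root
lattice, weight lattice and set of dominant weights are $Q$, $P$ and $P_+$.
Short roots have $|\alpha|^2=2$. We take $0<q<1$ and put $v=q^{1/2}$,
$d_\alpha=|\alpha|^2/2$ and $q_\alpha=q^{d_\alpha}$. For $\alpha=\alpha_i$ we
write $d_i$, $q_i$ and $v_i=q_i^{1/2}$. For $\mu\in P$ let
$\mu_i=(\mu,\alpha_i)/d_i$.

Fix a word $\vi=(i_1,\dots,i_L)$ in the letters $1,\dots,r$. A \emph{chord} is
a pair $J=(a,b)$ with $1\le a<b\le L$ and $i_a=i_b$. Chords are ordered
lexicographically. We put $\alpha_J=\alpha_{i_a}$, $q_J=q_{i_a}$ and
$\vg_J=\ve_a-\ve_b$, where the $\ve_a$ are the unit vectors of $\Z^L$.
For chords $J=(a,b)<J'=(a',b')$ let
\begin{equation*}
\cro(J,J')=\begin{cases}1&\text{if $a<a'<b<b'$,}\\
1/2&\text{if $J$ and $J'$ have a common endpoint,}\\
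0&\text{otherwise.}\end{cases}
\end{equation*}
For $\vs\in\Z^L$ define
\begin{equation}\label{S}
S_{\vs}=\sum_{\substack{n_J\in\Zp\\ \sum_J n_J\vg_J=\vs}}
q^{-\frac12\sum_{J<J'}\cro(J,J')(\alpha_J,\alpha_{J'})n_Jn_{J'}}
\prod_J\frac{(-q_J^{1/2})^{n_J}}{(q_J;q_J)_{n_J}}.
\end{equation}
The sum is finite, and it is empty unless $\vs$ lies in the lattice
\begin{equation*}
\Gamma=\bigl\{\vs\in\Z^L:\ s_1\alpha_{i_1}+\dots+s_L\alpha_{i_L}=0\bigr\}.
\end{equation*}

The bosonic side involves the simple modules $V_\la$, $\la\in P_+$, of the
quantum group $U_v(\g)$, taken over the reals. We recall the standard facts
that we use \cite{CP94,Lusztig93}. The weight spaces $V_\la[\mu]$ have their
classical dimensions, and on $V_\la[\mu]$ the Chevalley generators satisfy
\begin{equation}\label{comm}
E_iF_j-F_jE_i=\delta_{i,j}[\mu_i]_i,\qquad
[n]_i=\frac{v_i^n-v_i^{-n}}{v_i-v_i^{-1}}.
\end{equation}
There is a positive definite inner product for which the weight spaces are
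orthogonal and $E_i^*=F_i$. For any operator $Y_i$ carrying the index $i$ we
write $Y_i^{(n)}=Y_i^n/[n]_i!$, and $Y_i^{(n)}=0$ for $n<0$. For each $i$ the
module is an orthogonal sum of strings $\eta,F_i\eta,\dots,F_i^{(N)}\eta$ with
$E_i\eta=0$. Lusztig's operator $T_i=T'_{i,1}$ acts on such a string by
\begin{equation}\label{T}
T_iF_i^{(j)}\eta=(-1)^jv_i^{j(N-j+1)}F_i^{(N-j)}\eta .
\end{equation}
The $T_i$ map $V_\la[\mu]$ to $V_\la[\sigma_i\mu]$ and satisfy the braid
relations. Finally, put
\begin{equation}\label{g}
g_\la=q^{|\la|^2/2}\prod_{\alpha>0}\bigl(1-q^{(\la+\rho,\alpha)}\bigr)
=\sum_{w\in W}\sgn(w)\,q^{|\la+\rho-w\rho|^2/2}.
\end{equation}
The second equality is the Weyl denominator formula.

\begin{theorem}\label{main}
Let $\nu\in P$ be fixed by $\sigma_{i_L}\cdots\sigma_{i_1}$, and let
$\vd(\nu)\in\Gamma$ have components
$\delta_a=(\sigma_{i_{a-1}}\cdots\sigma_{i_1}\nu)_{i_a}$. Then
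\begin{equation}\label{BF}
\prod_{a=1}^L(q_{i_a};q_{i_a})_\infty
\sum_{\vs\in\Gamma}S_{\vs}S_{\vs+\vd(\nu)}
=q^{-|\nu|^2/2}\sum_{\la\in P_+}g_\la
\tr\bigl(T_{i_L}\cdots T_{i_1}\,\big|\,V_\la[\nu]\bigr).
\end{equation}
Both sides converge absolutely, and the identity also holds between formal
power series in $q^{1/2}$.
\end{theorem}

The choice $\nu=0$ is always allowed, and makes the left-hand side a sum of
squares. In that case the right-hand side depends only on the conjugacy class
of the braid represented by $\vi$.

In the proof we regard the right-hand side as a matrix element in a Hilbert
space, and compute it in a tensor product of two Fock spaces for Kashiwara's
$q$-bosons~\cite{Kashiwara91}. This tensor product is a version of the limit of
highest tensor lowest weight modules in Ref.~\cite[Part IV]{Lusztig93}. The
expansion of its bilinear form in pairings is due to Khovanov and
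Lauda~\cite{KL10}. The approach was suggested by the link between $q$-bosons
and quantized function algebras~\cite{KOY13}, and by the interpretation of the
Schur index as a squared norm~\cite{GT24}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\F$ be the free real algebra on $x_1,\dots,x_r$, graded by
$\deg x_i=\alpha_i$. We also write $x_i$ for left multiplication by $x_i$, and
define operators $\partial_i$ by $\partial_i1=0$ and
\begin{equation}\label{boson}
\partial_ix_j=v^{-(\alpha_i,\alpha_j)}x_j\partial_i+\frac{\delta_{i,j}}{1-q_i}.
\end{equation}
There is a symmetric bilinear form on $\F$ with $(1,1)=1$ for which
$\partial_i$ is adjoint to $x_i$ \cite[\S1.2]{Lusztig93}. Different degrees are
orthogonal.

Equation \eqref{boson} gives the following \emph{Wick rule} for $(1,Y1)$, where
$Y$ is a product of operators $x_i$ and $\partial_i$. Sum over all ways of
pairing off the factors by arcs, each of which joins an $x_i$ to a $\partial_i$
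that acts later. An arc of colour $i$ contributes $1/(1-q_i)$, and two crossing
arcs of colours $i$ and $j$ contribute $v^{-(\alpha_i,\alpha_j)}$.

For any $\nu\in P$ let $\M_\nu=\F\otimes\F$ and $\Omega=1\otimes1$. Give
$\F_\beta\otimes\F_\gamma$ the weight $\nu+\beta-\gamma$. On vectors of weight
$\mu$ define
\begin{equation}\label{EF}
E_i=x_i\otimes1+v_i^{-\mu_i-1}\,1\otimes\partial_i,\qquad
F_i=1\otimes x_i+v_i^{\mu_i-1}\,\partial_i\otimes1 .
\end{equation}
If $E_iF_j-F_jE_i$ is reordered by means of \eqref{boson}, the terms
$x_i\otimes x_j$, $\partial_j\otimes\partial_i$, $x_i\partial_j\otimes1$ and
$1\otimes x_j\partial_i$ cancel. What remains is
$\delta_{i,j}v_i(v_i^{-\mu_i}-v_i^{\mu_i})/(1-q_i)$, so \eqref{comm} holds on
$\M_\nu$. The Serre relations will not be needed.

On vectors of weight $\mu$ let $\langle\ ,\ \rangle$ be the tensor square of
the form on $\F$, multiplied by $v^{(|\mu|^2+|\nu|^2)/2}$. Different weights
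are taken to be orthogonal. Since
$|\mu+\alpha_i|^2-|\mu|^2=2d_i(\mu_i+1)$, the operators $E_i$ and $F_i$ are
adjoint.

\begin{lemma}\label{lem trace}
For every $\nu\in P$ and every word $Y$ of weight zero in the $E_i$ and $F_i$,
\begin{equation}\label{trace}
\langle\Omega,Y\Omega\rangle=\sum_{\la\in P_+}g_\la\tr(Y\,|\,V_\la[\nu]).
\end{equation}
\end{lemma}

\begin{proof}
Call the left-hand side $\phi_\nu(Y)$ and the right-hand side $\tau_\nu(Y)$.
We have $0<g_\la\le q^{|\la|^2/2}$, while $\dim V_\la$ and the norms of $E_i$
and $F_i$ on $V_\la$ grow at most exponentially in $|\la|$. Moreover
$V_\la[\nu]=0$ unless $|\la|\ge|\nu|$. So the series converges, and
$\tau_\nu(Y)\to0$ as $|\nu|\to\infty$. By \eqref{EF}, $\phi_\nu(Y)$ is
$q^{|\nu|^2/2}$ times a function of exponential growth, so it tends to zero too.

The second formula in \eqref{g} gives
\begin{equation*}
\sum_{\nu\in P}q^{|\nu|^2/2}\mathrm e^{\nu}\sum_{w\in W}\sgn(w)\mathrm e^{w\rho}
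=\sum_{\la\in P_+}g_\la\sum_{w\in W}\sgn(w)\mathrm e^{w(\la+\rho)}
\end{equation*}
as functions on the compact torus. By the Weyl character formula,
$\tau_\nu(1)=q^{|\nu|^2/2}$. This proves \eqref{trace} for the empty word.

If $Y$ has weight $-\alpha_i$, then
$\tau_\nu(YE_i)=\tau_{\nu+\alpha_i}(E_iY)$ by cyclicity of the trace. We claim
that also
\begin{equation}\label{cyc}
\phi_\nu(YE_i)=\phi_{\nu+\alpha_i}(E_iY).
\end{equation}
By \eqref{EF} and the Wick rule, both sides are sums over the pairings of the
letters $E_j$ with the letters $F_j$. An arc belongs to the first tensor factor
if its $E_j$ acts first, and to the second factor otherwise. The letters of $Y$
act on the same weights on both sides. Hence a given pairing can only
contribute differently through the arc that contains the displaced $E_i$.

Let the other end of this arc act on weight $\mu$. Let $\beta$ and $\gamma$ be
the sums of the roots of the other arcs that pass over this end, in the first
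and second factor respectively. Then $\mu=\nu+\alpha_i+\beta-\gamma$. Up to
common factors, the pairing contributes
\begin{equation*}
v^{|\nu|^2}\,v_i^{\mu_i-1}\,v^{-(\alpha_i,\beta)}\qquad\text{and}\qquad
v^{|\nu+\alpha_i|^2}\,v_i^{-\nu_i-1}\,v^{-(\alpha_i,\gamma)}
\end{equation*}
to the two sides. Both are equal to $v^{|\nu|^2+(\alpha_i,\nu-\gamma)+d_i}$,
which proves \eqref{cyc}.

Now put $D_\nu=\phi_\nu-\tau_\nu$, and suppose that for all $\nu$ it vanishes on
words shorter than $Y$. By \eqref{comm}, $D_\nu(Y)$ does not change when
adjacent letters $E_i$ and $F_j$ are interchanged. We may therefore take
$Y=Y_FY_E$, where $Y_E$ is a word in the $E_i$ of weight $\beta\neq0$ and $Y_F$
is a word in the $F_i$. Then
\begin{equation*}
D_\nu(Y_FY_E)=D_{\nu+\beta}(Y_EY_F)=D_{\nu+\beta}(Y_FY_E).
\end{equation*}
So $D_\nu(Y)=D_{\nu+n\beta}(Y)$ for all $n\geq 0$, and letting $n\to\infty$
gives $D_\nu(Y)=0$.
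\end{proof}

Let $\Hi_\nu$ be the Hilbert space of sequences $\xi=(\xi_\la)$ of linear maps
$\xi_\la\colon V_\la[\nu]\to V_\la$ with
\begin{equation*}
\|\xi\|^2=\sum_{\la\in P_+}g_\la\tr(\xi_\la^*\xi_\la)<\infty,
\end{equation*}
and let $\one\in\Hi_\nu$ be the sequence of inclusions. The operators $E_i$,
$F_i$ and $T_i$ act on sequences componentwise. The vectors $F_i^{(j)}\eta$ and
$F_i^{(N-j)}\eta$ in \eqref{T} have the same length, so $T_i$ has norm at most
one on $\Hi_\nu$.

By \eqref{EF}, the vector $F_{j_1}\cdots F_{j_n}E_{k_1}\cdots E_{k_m}\Omega$
equals $x_{k_1}\cdots x_{k_m}\otimes x_{j_1}\cdots x_{j_n}$ plus shorter terms.
Hence $\Omega$ generates $\M_\nu$. Lemma~\ref{lem trace} says that
$\langle Y\Omega,Y'\Omega\rangle=\langle Y\one,Y'\one\rangle$ for all words
$Y$ and $Y'$. It follows that
\begin{equation*}
\iota\colon\M_\nu\to\Hi_\nu,\qquad Y\Omega\mapsto Y\one
\end{equation*}
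is well defined, preserves the forms and commutes with the $E_i$ and $F_i$.
In particular the form on $\F$ is positive semidefinite.

We wish to compute $T_i$ on the image of $\iota$. For $s\in\Z$ define an
operator on $\F$ by
\begin{equation}\label{A}
A_{i,s}=\sum_{\substack{a,b\ge0\\ a-b=s}}(-v_i)^b\,v_i^{-ab}\,
x_i^{(a)}\partial_i^{(b)} .
\end{equation}

\begin{lemma}\label{lem step}
If $\xi\in\M_\nu$ has weight $\mu$, then
\begin{equation}\label{step}
T_i\,\iota(\xi)=(q_i;q_i)_\infty\sum_{s\in\Z}(-v_i)^s\,
\iota\bigl((A_{i,s}\otimes A_{i,s+\mu_i})\xi\bigr),
\end{equation}
with convergence in norm. Moreover
$\|A_{i,s}y\|\le v^{\max(0,-s)}\|y\|/(q)_\infty$ for $y\in\F$.
\end{lemma}

\begin{proof}
Only one colour occurs, so we drop the index $i$. Within this proof $q$ and $v$
stand for $q_i$ and $v_i$. (The bound in this form implies the stated one.)
If $\partial u=0$, then \eqref{boson} gives
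\begin{equation}\label{rank1}
\partial^{(b)}x^{(m)}u=\frac{v^{-b(m-b)}}{(q)_b}\,x^{(m-b)}u,\qquad
x^{(a)}x^{(j)}=v^{-aj}\frac{(q)_{a+j}}{(q)_a(q)_j}\,x^{(a+j)} .
\end{equation}
If $\partial^{m+1}y=0$, then $\partial^m$ kills $y$ minus a suitable multiple of
$x^{(m)}\partial^my$. Hence $\F=\bigoplus_m x^{(m)}\ker\partial$. For
$u,u'\in\ker\partial$ we have
$(x^{(m)}u,x^{(n)}u')=\delta_{m,n}(u,u')/(q)_m$.

Put $m'=m+s$ and $j=m-b$. From \eqref{A}, \eqref{rank1} and \eqref{qS} we get
\begin{equation}\label{Aaction}
\begin{split}
A_sx^{(m)}u&=(-v)^mv^{-mm'}(q)_{m'}
\sum_j\frac{(-1)^jq^{j(j-1)/2}}{(q)_j(q)_{m-j}(q)_{m'-j}}\;x^{(m')}u\\
&=\frac{(-v)^mv^{mm'}}{(q)_m}\,x^{(m')}u
\end{split}
\end{equation}
for $m'\geq 0$, and $A_sx^{(m)}u=0$ for $m'<0$. Thus $A_s$ multiplies lengths in
the $m$th summand by $v^{m+mm'}\bigl((q)_m(q)_{m'}\bigr)^{-1/2}$. Only
$m\ge\max(0,-s)$ contributes, and the bound follows.

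For nonzero homogeneous $u,u'\in\ker\partial$ write
$|m,n\rangle=x^{(m)}u\otimes x^{(n)}u'$. These vectors are mutually orthogonal,
and those of a fixed weight have bounded length. Below, $\ell$ denotes the value
of $\mu_i$ on the vector being acted upon. Define a linear map $R$ from the span
of the $|m,n\rangle$ to $\Hi_\nu$ by
\begin{equation}\label{R}
R|m,n\rangle=\sum_{\substack{m',n'\ge0\\ m'-n'=m-n-\ell}}
t\;\iota|m',n'\rangle,\qquad
t=(q)_\infty\frac{(-v)^{m'+n}\,v^{mm'+nn'}}{(q)_m(q)_n}.
\end{equation}
The series converges in norm because $t=O(v^{m'})$. By \eqref{Aaction},
equation \eqref{step} is equivalent to $T\iota=R$ for all $u$ and $u'$.

On every $V_\la$ we have
\begin{equation}\label{Trel}
T=\sum_{p\ge0}(-v)^pF^{(\ell+p)}E^{(p)},\qquad
TE=-v^{-\ell-2}FT,\qquad TF=-v^{\ell}ET .
\end{equation}
The last two relations are immediate from \eqref{T}. For the first, note that
by the $q$-binomial theorem the sum maps $F^{(j)}\eta$ to $F^{(N-j)}\eta$ times
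the coefficient of $z^j$ in
\begin{equation*}
\frac{(-v^{j-N+1}z;q)_{N-j}}{(-v^{j-N+1}z;q)_{N-j+1}}=\frac1{1+v^{N-j+1}z}.
\end{equation*}

We first apply $T$ to $|0,0\rangle$. Let $F=F'+F''$ be the two terms in
\eqref{EF}. They satisfy $F''F'=v^{-2}F'F''$, so that
\begin{equation*}
F^{(N)}=\sum_{a+b=N}v^{-ab+b(\ell-b)}\,\partial^{(b)}\otimes x^{(a)}.
\end{equation*}
Together with $E^{(p)}|0,0\rangle=|p,0\rangle$ and \eqref{rank1}, this yields
\begin{equation*}
F^{(\ell+p)}E^{(p)}|0,0\rangle
=\sum_{b\ge0}\frac{v^{b^2}}{(q)_b}\,|p-b,\ \ell+p-b\rangle .
\end{equation*}
Apply $\iota$, multiply by $(-v)^p$ and sum over $p$. The double series
converges absolutely in norm, and componentwise its sum is $T\iota|0,0\rangle$.
With $m'=p-b$, Euler's formula $\sum_b(-1)^bv^{b^2+b}/(q)_b=(q)_\infty$ now
gives $T\iota|0,0\rangle=R|0,0\rangle$.

The vector $|0,0\rangle$ generates the span of the $|m,n\rangle$ under $E$ and
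$F$. It is therefore enough to show that $R$ satisfies the last two relations
of \eqref{Trel}. By \eqref{EF} and \eqref{rank1},
\begin{align*}
(1-q)E|m,n\rangle&=v^{-m}(1-q^{m+1})|m+1,n\rangle+v^{-\ell-n}|m,n-1\rangle,\\
(1-q)F|m,n\rangle&=v^{-n}(1-q^{n+1})|m,n+1\rangle+v^{\ell-m}|m-1,n\rangle .
\end{align*}
Apply these formulas to \eqref{R} term by term and collect terms. In
$(1-q)(RE+v^{-\ell-2}FR)|m,n\rangle$ the coefficient of $\iota|m',n'\rangle$ is
\begin{equation*}
t\,\bigl\{v^{m'-m}+v^{-\ell-1-n-n'}(q^n-q^{n'})-v^{m-m'-2\ell-2}\bigr\},
\end{equation*}
which vanishes because $m'-m=n'-n-\ell-1$. In
$(1-q)(RF+v^{\ell}ER)|m,n\rangle$ the coefficient is
\begin{equation*}
t\,\bigl\{-v^{n'-n+1}+v^{\ell-m-m'}(q^{m'}-q^m)+v^{n-n'+2\ell-1}\bigr\},
\end{equation*}
which vanishes because there $m'-m=n'-n-\ell+1$.

Since $E$ and $F$ are unbounded, the termwise computation has to be justified.
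Truncate the series at a large value of $m'$. Everything then cancels except for
a bounded number of boundary terms. Their coefficients remain bounded, as
$t=O(v^{m'})$ and the coefficients of $E$ and $F$ are $O(v^{-m'})$. A bounded
orthogonal sequence converges weakly to zero, so the boundary terms tend to zero
in each component $\la$. Each component is finite dimensional, so $E$ and $F$
are continuous on it. Hence both relations hold in every component.
\end{proof}

Now let $\nu$ be as in the theorem. The right-hand side of \eqref{BF} is
$q^{-|\nu|^2/2}\langle\one,T_{i_L}\cdots T_{i_1}\one\rangle$. Since the $T_i$
are bounded, we may apply \eqref{step} $L$ times, starting from
$\one=\iota(\Omega)$. The value of $\mu_i$ at the $a$th step is $\delta_a$. Put
\begin{equation}\label{vev}
S'_{\vs}=(1,A_{i_L,s_L}\cdots A_{i_1,s_1}1).
\end{equation}
This vanishes unless $\vs\in\Gamma$, in which case
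$\prod_a(-v_{i_a})^{s_a}=1$. We thus obtain \eqref{BF} as an iterated sum, with
$S'$ in place of $S$. The bound in Lemma~\ref{lem step} gives
\begin{equation}\label{bound}
|S'_{\vs}|\le (q)_\infty^{-L}\,q^{(|s_1|+\dots+|s_L|)/4},
\end{equation}
so the sum converges absolutely.

To see that $S'_{\vs}=S_{\vs}$, insert \eqref{A} into \eqref{vev} and use the
Wick rule. Position $a$ carries a block $\partial^{(y_a)}$, which acts first,
and a block $x^{(z_a)}$, where $z_a-y_a=s_a$. Consider the pairings in which a
bundle of $n_J$ arcs runs from $a$ to $b$, for each chord $J=(a,b)$. Then
$\sum_Jn_J\vg_J=\vs$. Such a pairing amounts to distributing the operators of
each block over its bundles, and choosing a permutation within each bundle.
The contributions are as follows, with $i$ the colour concerned.

Two bundles with four distinct endpoints cross exactly when their chords do.
This gives the terms of \eqref{S} with $\cro(J,J')=1$. If two arcs in different
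bundles start in the same block, then their order in that block decides whether
they cross. Summing over the distributions of the block therefore gives the
$q$-multinomial coefficient
\begin{equation*}
v_i^{-\sum_{J<J'}n_Jn_{J'}}\,[z_a]_i!\Big/\prod_J[n_J]_i!\,,
\end{equation*}
where $J$ and $J'$ run over the chords starting at $a$. The same holds for the
chords ending at $a$. The numerators cancel the factorials in the divided
powers. An arc ending at $a$ never crosses one starting at $a$, but \eqref{A}
supplies the factor $v_i^{-y_az_a}$. These powers of $v_i$ make up the terms with
$\cro(J,J')=1/2$. The permutations of a bundle of $n$ arcs sum to
$v_i^{-n(n-1)/2}[n]_i!$, so the bundle is left with
\begin{equation*}
\frac{(-v_i)^n\,v_i^{-n(n-1)/2}}{(1-q_i)^n[n]_i!}=\frac{(-v_i)^n}{(q_i;q_i)_n}.
\end{equation*}
The product of all these contributions is the summand of \eqref{S}.

Finally, each $S_{\vs}$ is a rational function of $v$ and obeys \eqref{bound}.
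Each trace in \eqref{BF} is a Laurent polynomial in $v$, bounded by $\dim V_\la$
for $0<v<1$. So both sides converge as formal series, and for any $N$ all
sufficiently distant tails are $O(v^N)$ as $v\to0$. The two formal series are
therefore asymptotic expansions of the same function, and coincide.
\end{proof}

\section{Rogers--Ramanujan identities}\label{sec RR}

Lemma~\ref{lem step} plays the part that the Burge transform plays in rank one.
The initial identity is that of the empty word, and each identity has $r$
descendants. In this section we follow the branch
\begin{equation}\label{cox}
\vi=(1,2,\dots,r)^k,\qquad k\ge1,
\end{equation}
for any numbering of the simple roots. Along it the quantum group can be
eliminated from \eqref{BF}.

Let $c=\sigma_r\cdots\sigma_1$. This Coxeter element has order $h$. At $q=1$ the
operator $T_i$ becomes the usual lift of $\sigma_i$ to the simply connected group
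of $\g$. Let $\dot c$ be the resulting lift of $c$, and let $\bar V_\la$ be the
simple $\g$-module of highest weight $\la$.

\begin{theorem}\label{thm cox}
For the word \eqref{cox} and any $\nu\in P$ with $c^k\nu=\nu$,
\begin{multline}\label{coxid}
\prod_{i=1}^r(q_i;q_i)_\infty^k\sum_{\vs\in\Gamma}S_{\vs}S_{\vs+\vd(\nu)}\\
=q^{-\frac{h+k}{2h}|\nu|^2}\sum_{\la\in P_+}g_\la\,
q^{\frac{k}{2h}(\la,\la+2\rho)}\tr\bigl(\dot c^{\,k}\,\big|\,\bar V_\la[\nu]\bigr).
\end{multline}
If $k$ is prime to $h$ and $K=h+k$, then
\begin{equation}\label{prod}
\sum_{\vs\in\Gamma}S_{\vs}^2=
\prod_{i=1}^r\frac{(q_i^K;q_i^K)_\infty}{(q_i;q_i)_\infty^k}
\prod_{\alpha>0}
\bigl(q^{(\rho,\alpha)},\,q_\alpha^Kq^{-(\rho,\alpha)};\,q_\alpha^K\bigr)_\infty .
\end{equation}
For simply laced $\g$ this is \eqref{ADE}.
\end{theorem}

\begin{proof}
We argue as Rosso and Jones~\cite{RJ93} did for torus knots. Put
$T_c=T_r\cdots T_1$. The braid relations imply $T_c^h=T_{w_0}^2$, where $w_0$ is
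the longest element of $W$~\cite{BS72}. It is well known that on $V_\la[\mu]$
\begin{equation}\label{twist}
T_{w_0}^2=(-1)^{(\la,2\rho^\vee)}\,v^{(\la,\la+2\rho)-|\mu|^2},
\end{equation}
where $2\rho^\vee$ is the sum of the positive coroots. Indeed, on the highest
weight vector this follows from \eqref{T}. When $w\alpha_i=\alpha_j$, the
operator $T_w$ conjugates $E_i,F_i$ into $E_j,F_j$~\cite{Lusztig93}. Taking
$w=w_0\sigma_i$ and using \eqref{Trel}, we get
$T_{w_0}^2F_i=v_i^{2\mu_i-2}F_iT_{w_0}^2$ on $V_\la[\mu]$, which gives
\eqref{twist} for all weights.

By \eqref{twist}, the operator
$q^{\frac{k}{2h}(|\nu|^2-(\la,\la+2\rho))}T_c^k$ on $V_\la[\nu]$ has order
dividing $2h$. Its trace thus lies in a finite set. The trace is also continuous
for $0<q\le1$, so it equals its value at $q=1$. Substitution into \eqref{BF}
proves \eqref{coxid}.

Let $k$ be prime to $h$ and take $\nu=0$. The characters of $W$ are rational, so
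$c^k$ and $c$ have the same trace on $\bar V_\la[0]$. As $c$ fixes no nonzero
weight, this is the trace of $\dot c$ on all of $\bar V_\la$. By a theorem of
Kostant~\cite{Kostant76}, it equals $\sgn(w)$ if $\la+\rho=w\rho+h\beta$ with
$w\in W$ and $\beta\in Q$, and vanishes if there is no such representation.
(The element $\dot c$ is conjugate to $\exp(2\pi\mathrm i\rho^\vee/h)$. The
statement then follows from the Weyl character formula, since $\rho$ is the only
weight inside the fundamental alcove of $W\ltimes hQ$.)

Using the second formula in \eqref{g}, and writing $\kappa=w\rho+h\beta$, we
find that the right-hand side of \eqref{coxid} is
\begin{equation*}
\sum_{w\in W}\sum_{\beta\in Q}\sgn(w)\,
q^{\frac{K}{2h}(|\kappa|^2-|\rho|^2)-(\kappa-\rho,\rho)} .
\end{equation*}
Macdonald's identity~\cite{Macdonald72} states that
\begin{equation*}
\sum_{w\in W}\sum_{\beta\in Q}\sgn(w)\,
p^{\frac{1}{2h}(|\kappa|^2-|\rho|^2)}\mathrm e^{\kappa-\rho}
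=\prod_{i=1}^r(p^{d_i};p^{d_i})_\infty\prod_{\alpha>0}
(\mathrm e^{-\alpha},p^{d_\alpha}\mathrm e^{\alpha};p^{d_\alpha})_\infty .
\end{equation*}
Setting $p=q^K$ and $\mathrm e^{-\alpha}=q^{(\rho,\alpha)}$ gives \eqref{prod}.

For simply laced $\g$, the number of roots with $(\rho,\alpha)=j>0$ is the
number of exponents $e_i\ge j$. Also the map $e\mapsto h-e$ permutes the
exponents. The numerator of \eqref{prod} is therefore
\begin{equation*}
\prod_{i=1}^r\Bigl\{\prod_{j=1}^{e_i}(q^j;q^K)_\infty
\prod_{j=e_i+k}^{K}(q^j;q^K)_\infty\Bigr\}.
\end{equation*}
Division by $(q)_\infty^r$ gives \eqref{ADE}.
\end{proof}

\section{The C\'ordova--Shao conjecture}\label{sec CS}

We begin with the definitions of Ref.~\cite{CS16}. A quiver determines a lattice
$\Gamma$ with a basis of \emph{simple charges}, one for each vertex. It also
determines a skew form $\langle\ ,\ \rangle$, which counts the arrows between
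vertices with sign. The quantum torus and the quantum dilogarithm are given by
\begin{equation*}
X_{\vg}X_{\vg'}=v^{\langle\vg,\vg'\rangle}X_{\vg+\vg'},\qquad
\E(X)=\frac1{(-vX;q)_\infty}=\sum_{n=0}^\infty\frac{(-vX)^n}{(q)_n}.
\end{equation*}
To mutate a basis at one of its elements $\vg$, replace $\vg$ by $-\vg$, and
every other element $\vg'$ by $\vg'+\max(0,-\langle\vg,\vg'\rangle)\vg$.
A \emph{maximal green sequence} starts from the simple charges, mutates only at
nonnegative combinations $\vg^{(1)},\vg^{(2)},\dots$ of them, and ends with their
negatives. In physical terms it lists the BPS particles of a finite chamber. The
product
\begin{equation*}
\mathbb S=\E(X_{\vg^{(1)}})\,\E(X_{\vg^{(2)}})\cdots
\end{equation*}
is the same for all maximal green sequences~\cite{Keller11}.

Let $\bar{\mathbb S}$ be the image of $\mathbb S$ under
$X_{\vg}\mapsto X_{-\vg}$. The Kontsevich--Soibelman operator is
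$\mathbb S\bar{\mathbb S}$. Put $\Tr X_{\vg}=z^{\vg}$ if $\vg$ lies in the radical
of the form (the flavour lattice), and $\Tr X_{\vg}=0$ otherwise. C\'ordova and
Shao's expression for the Schur index is
\begin{equation}\label{I}
\I(q,z)=(q)_\infty^{\operatorname{rank}\langle\,,\,\rangle}\,
\Tr(\mathbb S\bar{\mathbb S}).
\end{equation}

Now let $\g$ be simply laced, and let $\vi$ contain every letter. Equip the
lattice $\Gamma$ of Section~2 with the restriction of the form
\begin{equation*}
\langle\ve_a,\ve_b\rangle=\tfrac12\sgn(a-b)\,(\alpha_{i_a},\alpha_{i_b}).
\end{equation*}
As simple charges take the $\vg_J$ for which $J$ joins successive occurrences of
a letter. This defines a quiver $Q_{\vi}$. For $J=(a,b)$ we have
\begin{equation}\label{pair}
\langle\vg_J,\ve_x\rangle=\begin{cases}-(\alpha_J,\alpha_{i_x})&\text{if $a<x<b$,}\\
-1&\text{if $x=a$ or $x=b$,}\\ 0&\text{otherwise,}\end{cases}
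\end{equation}
and hence
\begin{equation}\label{pair2}
\langle\vg_J,\vg_{J'}\rangle=-\cro(J,J')(\alpha_J,\alpha_{J'})
\qquad\text{for $J<J'$.}
\end{equation}
For the word \eqref{cox} the vertices are the pairs $(i,t)$ with $1\le i\le r$
and $1\le t<k$. There are arrows $(i,t+1)\to(i,t)$, and arrows
$(i,t)\to(j,t)\to(i,t+1)$ for adjacent nodes $i<j$. This is the triangle product
of the Dynkin quivers of $\g$ and A$_{k-1}$, which is a BPS quiver of the
$(\g,\mathrm A_{k-1})$ theory~\cite{CNV10}.

\begin{theorem}\label{thm CS}
Let $w=\sigma_{i_L}\cdots\sigma_{i_1}$, and let $f$ be the rank of the lattice
$P^w$ of weights fixed by $w$. The flavour lattice of $Q_{\vi}$ is
$\vd(P^w)\cong P^w$, and
\begin{equation}\label{CSgen}
\I(q,z)=\frac1{(q)_\infty^{r+f}}\sum_{\nu\in P^w}z^{\nu}q^{-|\nu|^2/2}
\sum_{\la\in P_+}g_\la\tr\bigl(T_{i_L}\cdots T_{i_1}\,\big|\,V_\la[\nu]\bigr).
\end{equation}
In particular, for the $(\g,\mathrm A_{k-1})$ theory with $k$ prime to $h$, the
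series $\I$ is the vacuum character on the right of \eqref{ADE}.
\end{theorem}

\begin{proof}
We first check that the $\vg_J$, in lexicographic order, form a maximal green
sequence. This sequence was found by Shen and Weng~\cite{SW21}. We claim that
just before the mutation at $J=(a,b)$ the basis is as follows. For each letter,
list its positions $\ge a$ in increasing order, followed by its positions $<a$ in
decreasing order. In the list of the letter $i_a$, move $a$ so that it directly
precedes $b$. The basis consists of the vectors $\ve_x-\ve_y$ for which $x$
directly precedes $y$ in one of the lists.

The claim holds initially. On the list of a letter other than $i_a$ the function
\eqref{pair} is weakly decreasing, so the mutation does not affect this list.
On the list of $i_a$ the function takes the values
$-2,\dots,-2,-1,-1,0,\dots,0$. So the mutation negates $\ve_a-\ve_b$ and adds it
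to the neighbouring basis vectors, which amounts to interchanging $a$ and $b$.
This proves the claim by induction. At the end every list is reversed, so the
sequence is maximal green. Expanding the dilogarithms and using \eqref{pair2}, we
obtain
\begin{equation*}
\mathbb S=\sum_{\vs\in\Gamma}S_{\vs}X_{\vs}.
\end{equation*}

Next let $\vd\in\Gamma$ and $\beta_a=\sum_{b\le a}\delta_b\alpha_{i_b}$. Since
$\beta_L=0$, we have
$\langle\vd,\ve_a\rangle=-(\alpha_{i_a},\beta_{a-1})-\delta_a$. The vector $\vd$
lies in the radical exactly when this integer depends only on $i_a$. As every
letter occurs, this means that it equals $-(\alpha_{i_a},\nu)$ for a unique
$\nu\in P$. Equivalently,
$\nu-\beta_a=\sigma_{i_a}(\nu-\beta_{a-1})$ for all $a$, which says that
$\nu\in P^w$ and $\vd=\vd(\nu)$.

The form on $\Gamma$ therefore has rank $L-r-f$, and
\begin{equation*}
\Tr(\mathbb S\bar{\mathbb S})=\sum_{\nu\in P^w}z^\nu
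\sum_{\vs\in\Gamma}S_{\vs+\vd(\nu)}S_{\vs}.
\end{equation*}
Theorem~\ref{main} now gives \eqref{CSgen}. If $w=c^k$ with $k$ prime to $h$,
then $f=0$ and the last assertion follows from Theorem~\ref{thm cox}.
\end{proof}

Other quivers in the same mutation class, such as the square product, give the
same value of \eqref{I}. This is a consequence of the mutation rule for
Donaldson--Thomas series~\cite{KS08,Keller11}, which reads as follows. For a
simple charge $\vg$ one has
$\mathbb S=\E(X_{\vg})U=U'\E(X_{\vg})$, where $U$ and $U'$ have finitely many
terms on each line $\vs+\Z\vg$, and the series of the mutated quiver is
$U\E(X_{-\vg})$.

On a line with $\langle\vg,\vs\rangle=n$, write $x^j$ for $X_{\vs+j\vg}$. The two
factorizations show that the old and the new series are
\begin{equation*}
\frac{p(x)}{(-v^{|n|+1}x;q)_\infty}\qquad\text{and}\qquad
\frac{x^{\max(0,-n)}\,p(x)}{(-v^{|n|+1}/x;q)_\infty}
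\end{equation*}
for a Laurent polynomial $p$. Both converge on $|x|=1$, where their ratio has
modulus one and depends only on $n$. By Parseval's identity, each coefficient of
$z$ in \eqref{I} is unchanged.

\section{Special cases of Theorem~\ref{main}}\label{sec special}

\subsection{Bailey's lemma}
Let $\g=\mathrm A_1$ and $\vi=1^k$. By \eqref{Aaction} and \eqref{vev}, each
nonzero $S_{\vs}$ is a single product. Taking $\nu=0$ and $n_k=0$, we obtain
\begin{equation*}
(q)_\infty^k\sum_{n_1,\dots,n_{k-1}\ge0}\,
\prod_{a=1}^{k-1}\frac{q^{n_an_{a+1}+n_a}}{(q)_{n_a}^2}
=\sum_{j=0}^\infty(-1)^{kj}q^{j^2+kj(j+1)/2}(1-q^{2j+1}).
\end{equation*}
These are the known rank-one identities~\cite{CS16,JM21}, and $k=3$ gives
\eqref{RR2}. Adding two letters multiplies the $j$th term on the right by
$q^{j^2+j}$, just as one step of the Bailey chain relative to $q$ does. In this
sense \eqref{step} is a square root of the Bailey step. For general $\g$,
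equation \eqref{twist} shows that the analogous multiplication by
$q^{(\la,\la+2\rho)/2}$ is a product of $rh$ transformations \eqref{step}. This
is why \eqref{prod} reaches every residue class prime to $h$ from a single
initial identity.

\subsection{The E$_6$ and E$_8$ sums}
If $Q_{\vi}$ is a tree, order its simple charges so that
$\langle\vg,\vg'\rangle\ge0$ whenever $\vg$ precedes $\vg'$. They then form a
maximal green sequence, and each nonzero $S_{\vs}$ is again a single product.
Hence $\sum S_{\vs}^2$ equals
\begin{equation*}
G(Q_{\vi})=\sum_{n_x\ge0}\frac{q^{\sum_{x\sim y}n_xn_y+\sum_xn_x}}
{\prod_x(q)_{n_x}^2},
\end{equation*}
where $x$ runs over the vertices and $x\sim y$ over the edges.

For $\g=\mathrm A_2$ the words $1^32\,1^32$ and $1^52\,1^32$ give the trees E$_6$
and E$_8$. Since $T_2T_1^3T_2=T_c^3\,T_1^{-1}T_2T_1^{-1}$, their braids are
conjugate to $T_c^4$ and $T_c^5$. Theorems~\ref{main} and~\ref{thm cox}
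therefore prove two further identities predicted in Ref.~\cite{CS16}:
\begin{align*}
(q)_\infty^6\,G(\mathrm E_6)&=\frac1{(q^2,q^3,q^3,q^4,q^4,q^5;q^7)_\infty},\\
(q)_\infty^8\,G(\mathrm E_8)&=
\frac1{(q^2,q^3,q^3,q^4,q^4,q^5,q^5,q^6;q^8)_\infty}.
\end{align*}

\subsection{False theta functions}
Let $\g$ be simply laced and $k=(p-1)h$ with $p\ge2$. Then $c^k=1$, and
$\dot c^{\,k}$ acts on $\bar V_\la[\nu]$ by the sign $(-1)^{(p-1)(\nu,2\rho)}$,
which we absorb into $z^\nu$. Equations \eqref{coxid} and \eqref{CSgen} give
\begin{equation*}
\I(q,z)=\frac1{(q)_\infty^{2r}}\sum_{\la\in P_+}g_\la\,
q^{\frac{p-1}2(\la,\la+2\rho)}
\sum_{\nu\in P}\dim\bar V_\la[\nu]\;q^{-\frac p2|\nu|^2}z^\nu .
\end{equation*}
In type A this is the index that Buican and Nishinaka~\cite{BN17} proposed on the
basis of $q$-deformed Yang--Mills theory. Its constant term in $z$ is the
identity
\begin{equation*}
(q)_\infty^{rk}\sum_{\vs\in\Gamma}S_{\vs}^2
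=\sum_{\la\in P_+}\dim\bar V_\la[0]\;q^{\frac p2|\la|^2+(p-1)(\la,\rho)}
\prod_{\alpha>0}\bigl(1-q^{(\la+\rho,\alpha)}\bigr).
\end{equation*}
Up to a power of $q$, the right-hand side is the false theta function of rank $r$
that forms the numerator of the vacuum character of the singlet $W$-algebra
attached to $\g$ and $p$~\cite{BM17}.

\begin{thebibliography}{99}

\bibitem{Andrews74}
G. E. Andrews,
\textit{An analytic generalization of the Rogers--Ramanujan identities for odd moduli},
Proc. Nat. Acad. Sci. USA \textbf{71} (1974) 4082--4085.

\bibitem{ASW99}
G. E. Andrews, A. Schilling and S. O. Warnaar,
\textit{An A$_2$ Bailey lemma and Rogers--Ramanujan-type identities},
J. Amer. Math. Soc. \textbf{12} (1999) 677--702.

\bibitem{Bailey49}
W. N. Bailey,
\textit{Identities of the Rogers--Ramanujan type},
Proc. London Math. Soc. (2) \textbf{50} (1949) 1--10.

\bibitem{BS72}
E. Brieskorn and K. Saito,
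\textit{Artin-Gruppen und Coxeter-Gruppen},
Invent. Math. \textbf{17} (1972) 245--271.

\bibitem{BM17}
K. Bringmann and A. Milas,
\textit{W-algebras, higher rank false theta functions, and quantum dimensions},
Selecta Math. \textbf{23} (2017) 1249--1278.

\bibitem{BN17}
M. Buican and T. Nishinaka,
\textit{On irregular singularity wave functions and superconformal indices},
J. High Energy Phys. \textbf{09} (2017) 066.

\bibitem{Burge93}
W. H. Burge,
\textit{Restricted partition pairs},
J. Combin. Theory Ser. A \textbf{63} (1993) 210--222.

\bibitem{CNV10}
S. Cecotti, A. Neitzke and C. Vafa,
\textit{R-twisting and 4d/2d correspondences},
arXiv:1006.3435.

\bibitem{CP94}
V. Chari and A. Pressley,
\textit{A Guide to Quantum Groups}
(Cambridge University Press, Cambridge, 1994).

\bibitem{CF13}
I. Cherednik and B. Feigin,
\textit{Rogers--Ramanujan type identities and Nil-DAHA},
Adv. Math. \textbf{248} (2013) 1050--1088.

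\bibitem{CS16}
C. C\'ordova and S.-H. Shao,
\textit{Schur indices, BPS particles, and Argyres--Douglas theories},
J. High Energy Phys. \textbf{01} (2016) 040.

\bibitem{GT24}
D. Gaiotto and J. Teschner,
\textit{Schur quantization and complex Chern--Simons theory},
arXiv:2406.09171.

\bibitem{GOW16}
M. J. Griffin, K. Ono and S. O. Warnaar,
\textit{A framework of Rogers--Ramanujan identities and their arithmetic properties},
Duke Math. J. \textbf{165} (2016) 1475--1527.

\bibitem{HLO26}
Y. Huang, K. Lau and K. Ono,
\textit{Rogers--Ramanujan identities from the geometry of $X^a=Y^b$},
arXiv:2609.20567.

\bibitem{JM21}
C. Jennings-Shaffer and A. Milas,
\textit{Further $q$-series identities and conjectures relating false theta
functions and characters},
Contemp. Math. \textbf{768} (2021) 253--269.

\bibitem{Kashiwara91}
M. Kashiwara,
\textit{On crystal bases of the $q$-analogue of universal enveloping algebras},
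Duke Math. J. \textbf{63} (1991) 465--516.

\bibitem{Keller11}
B. Keller,
\textit{On cluster theory and quantum dilogarithm identities},
in Representations of Algebras and Related Topics
(Eur. Math. Soc., Z\"urich, 2011) 85--116.

\bibitem{KL10}
M. Khovanov and A. D. Lauda,
\textit{A categorification of quantum $\mathrm{sl}(n)$},
Quantum Topol. \textbf{1} (2010) 1--92.

\bibitem{KS08}
M. Kontsevich and Y. Soibelman,
\textit{Stability structures, motivic Donaldson--Thomas invariants and cluster
transformations},
arXiv:0811.2435.

\bibitem{Kostant76}
B. Kostant,
\textit{On Macdonald's $\eta$-function formula, the Laplacian and generalized exponents},
Adv. Math. \textbf{20} (1976) 179--212.

\bibitem{KOY13}
A. Kuniba, M. Okado and Y. Yamada,
\textit{A common structure in PBW bases of the nilpotent subalgebra of
$U_q(\g)$ and quantized algebra of functions},
SIGMA \textbf{9} (2013) 049.

\bibitem{LW84}
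J. Lepowsky and R. L. Wilson,
\textit{The structure of standard modules, I: Universal algebras and the
Rogers--Ramanujan identities},
Invent. Math. \textbf{77} (1984) 199--290.

\bibitem{Lusztig93}
G. Lusztig,
\textit{Introduction to Quantum Groups}
(Birkh\"auser, Boston, 1993).

\bibitem{Macdonald72}
I. G. Macdonald,
\textit{Affine root systems and Dedekind's $\eta$-function},
Invent. Math. \textbf{15} (1972) 91--143.

\bibitem{RJ93}
M. Rosso and V. Jones,
\textit{On the invariants of torus knots derived from quantum groups},
J. Knot Theory Ramifications \textbf{2} (1993) 97--112.

\bibitem{SW00}
A. Schilling and S. O. Warnaar,
\textit{A generalization of the $q$-Saalsch\"utz sum and the Burge transform},
in Physical Combinatorics, Progr. Math. \textbf{191}
(Birkh\"auser, Boston, 2000) 163--183.

\bibitem{SW21}
L. Shen and D. Weng,
\textit{Cluster structures on double Bott--Samelson cells},
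Forum Math. Sigma \textbf{9} (2021) e66.

\bibitem{SXY17}
J. Song, D. Xie and W. Yan,
\textit{Vertex operator algebras of Argyres--Douglas theories from M5-branes},
J. High Energy Phys. \textbf{12} (2017) 123.

\bibitem{Warnaar23}
S. O. Warnaar,
\textit{The A$_2$ Andrews--Gordon identities and cylindric partitions},
Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023) 715--765.

\end{thebibliography}

\end{document}
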